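\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{tikz-cd}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{conj}{Conjecture (Milnor)}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
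\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\arr}{\rightarrow}
\newcommand{\se}{\subseteq}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Oo}{{\rm O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The second homology of real and $p$-adic Lie groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every abstract extension of a real or $p$-adic Lie group with finite kernel is a
covering of topological groups. In particular, Milnor's conjecture on the homology of Lie groups
made discrete holds in degree two for all Lie groups. We compute the Schur multiplier of every
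connected semisimple real Lie group, including the ten exceptional cases left open by Sah. We also
prove the conjecture in degree three for the compact groups of types $E_6$, $E_7$ and $E_8$.
\end{abstract}
\maketitle

The homology of a Lie group $G$, regarded as an abstract group, governs the characteristic classes
of flat $G$-bundles. It is closely tied to algebraic $K$-theory \cite{suslin}, \cite{sah3} and to
scissors congruence \cite{dps}, \cite{dupont}. With integral coefficients it is usually
uncountable. With finite coefficients it is expected to depend only on the topology of $G$
\cite{milnor}.

\begin{conj}
For a real Lie group $G$ with classifying space $BG$ and a prime $\ell$, the natural map
$H_i(G,\F_\ell)\arr H_i(BG,\F_\ell)$ is an isomorphism for every $i$.
\end{conj}

Milnor proved this for solvable groups. He also showed that the map is surjective whenever $G$ has
finitely many components. Suslin \cite{suslin} proved the conjecture for $\SL_n(\R)$ and
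$\SL_n(\C)$ in the stable range. The first non-trivial degree is $i=2$, where the question is
whether all central extensions of $G$ with kernel $\F_\ell$ are topological. Sah and Wagoner
\cite{sah-wagoner} and Sah \cite{sah1} answered it for most simple groups by computing their Schur
multipliers. Their methods rest on presentations by root subgroups and on homological stability.
They leave out the ten real forms of types $F_4$, $E_6$, $E_7$ and $E_8$ which are not quasi-split,
among them the four compact forms.

The same question can be asked for $p$-adic Lie groups. Sury \cite{sury} treated solvable groups
and Chevalley groups, and the question was taken up for pro-$p$ groups in \cite{fkrs}. To our
knowledge the general case has remained open, both over $\R$ and over $\q_p$. We settle the two
cases by one argument, which does not use the classification of simple Lie algebras (see
Theorem~\ref{cover} and Corollaries~\ref{milnor2} and~\ref{padic}).

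\begin{thmA}
Let $G$ be a real or $p$-adic Lie group and let $\pi:E\arr G$ be a surjective homomorphism of
abstract groups with finite kernel. Then $E$ has a unique group topology for which $\pi$ is a local
homeomorphism. Moreover:
\par {\rm (i)} Milnor's conjecture holds in degrees $i\leq 2$ for every real Lie group.
\par {\rm (ii)} If $G$ is a compact $p$-adic Lie group and $A$ is a finite discrete $G$-module,
then the map $H^2_{\rm cont}(G,A)\arr H^2(G,A)$ is an isomorphism.
\end{thmA}

Over $\R$ the method also gives the integral homology (see Corollary~\ref{torus} and
Corollary~\ref{schur-all}). Let $K_2(\C)^+$ be the subgroup of $K_2(\C)$ fixed by complex
conjugation.

\begin{thmB}
Let $G$ be a connected semisimple real Lie group. For any Cartan subalgebra $\ft$ of its Lie
algebra $\fg$, the sequence
\[
H_2(\exp\ft,\z)\arr H_2(G,\z)\arr \pi_1(G)\arr 0
\]
is exact. If $\fg$ is the sum of $r$ absolutely simple ideals and $s$ complex simple ideals, then
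\[
H_2(G,\z)\simeq \pi_1(G)\oplus (K_2(\C)^+)^{r}\oplus K_2(\C)^{s}.
\]
\end{thmB}

In degree three we obtain only a partial result (see Theorem~\ref{degree3} and Remark~\ref{left}).

\begin{thmC}
Milnor's conjecture holds in degrees $i\leq 3$ for the compact Lie groups of types $E_6$, $E_7$ and
$E_8$.
\end{thmC}

Our argument has a parallel in the work of Mirzaii and Torres P\'erez \cite{mt} on $\PSL_2$ (see also \cite{mt0}).
They measure the homology of the group against that of the diagonal torus and its normalizer, and
they describe the difference by configurations of points on the projective line. The contribution
of the torus is then reduced by means of the Weyl element, and what survives is detected over an
algebraically closed field. In total degree two their spectral sequence has three terms. One is
generated by the classes $\cc(a,b)$ of pairs of diagonal matrices, one is a group of roots of
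unity, and one is built from the orbits of triples of points. Over $\R$ or $\q_p$ these orbits are
open. Thus no continuous parameter is left once the classes $\cc(a,b)$ are factored out.

We show that this last property holds for every semisimple Lie group. We work
with tuples of conjugates of elements of one torus. The orbits of $G$ on such tuples are far
from open, so we allow further moves, called twists. Each twist costs one class $\cc(a,b)$. The
twists are an algebraic form of Goldman's twist flows \cite{goldman}, and the idea that such flows
are locally transitive comes from the ergodicity theorems of Pickrell and Xia \cite{px} and of
Goldman and Xia \cite{gx}. We prove directly the form of transitivity that we need. The Weyl group
and the passage to $\C$ then play roles similar to those in \cite{mt}. For Theorem C the projective line is
replaced by a Tits building; compare Borovoi's presentation of a compact group by its subgroups of
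rank two \cite{borovoi}.

Section~\ref{sec1} introduces the twists and determines the directions in which they move a
configuration. Section~\ref{sec2} contains the central result of the paper, a criterion for a
central extension to split near the identity. Theorem A is deduced from it in Section~\ref{sec3}.
The proof of Theorem B is completed in Section~\ref{sec4}, and Theorem C is proved in
Section~\ref{sec5}.

\medskip
\noindent{\bf Notations.}
The field $k$ is $\R$ or $\q_p$, and a Lie group is a finite-dimensional analytic group over $k$.
The groups $H_i(G,-)$ and $H^i(G,-)$ always refer to the abstract group $G$. We write $G^\delta$
for $G$ with the discrete topology. For commuting $a,b\in G$, the class of the cycle $[a|b]-[b|a]$
in $H_2(G,\z)$ is denoted by $\cc(a,b)$. For fixed $a$, the map $b\mapsto\cc(a,b)$ is a
homomorphism on the centralizer of $a$. If $G$ is abelian, these classes generate
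$H_2(G,\z)\simeq\bigwedge^2_\z G$.

The Lie algebra of $G$ is $\fg$, and tangent spaces of $G$ are identified with $\fg$ by right
translation. We write $gX$ for $\Ad(g)X$ and put $\fg^g:=\{X\in\fg: gX=X\}$. If $E\arr G$ is a
central extension, then $G$ acts on $E$ by conjugation, and we denote this action by
$e\mapsto {}^ge$. Products are taken in increasing order of the index.

\section{Configurations and their twists}\label{sec1}

Let $G$ be a Lie group. If $k=\R$, let $G_0$ be its identity component and put $L=\fg$. If
$k=\q_p$, let $G_0$ be an open subgroup given by a small lattice $L\se\fg$ with the Hausdorff
product \cite[Chap.~III, \S\S4, 7]{bourbaki}. In both cases $\exp$ is defined on $L$, its image
generates $G_0$, and for $g\in G_0$ and $X,Y\in L$ we have
\[
g\exp(X)g^{-1}=\exp(gX),\qquad \Ad(\exp X)=e^{\ad X},
\]
and $\exp(X+Y)=\exp X\exp Y$ if $[X,Y]=0$.

In this section we assume that $G=G_0$ and that $\fg$ is non-zero and semisimple. The Killing form
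$\kappa$ is non-degenerate and $G$-invariant. Hence for every $g\in G$,
\begin{equation}\label{perp}
(\fg^g)^\perp=(1-g)\fg.
\end{equation}
Let $\Aa$ be the associative subalgebra of ${\rm End}_k(\fg)$ generated by $1$ and $\ad\fg$.

\begin{lem}\label{algebra}
The algebra $\Aa$ is semisimple and the form $(a,b)\mapsto\tr(ab)$ on $\Aa$ is non-degenerate.
For any non-empty open subset $V$ of $G$, the linear span of $\Ad(V)$ is $\Aa$.
\end{lem}
\begin{proof}
The $\Aa$-submodules of $\fg$ are its ideals. So $\fg$ is a faithful semisimple $\Aa$-module, and
$\Aa$ is semisimple. The radical of the trace form is an ideal whose elements $a$ satisfy
$\tr(a^j)=0$ for all $j\geq 1$. It is therefore a nil ideal, and hence zero.

Since $\Aa$ contains $e^{\ad X}$ for $X\in L$, it contains $\Ad(G)$. Let $v\in V$ and
$X_1,\dots,X_r\in\fg$. The span of $\Ad(V)$ contains
$\Ad(v)e^{s_1\ad X_1}\cdots e^{s_r\ad X_r}$ for all small $s_1,\dots,s_r$. Differentiating, we see
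that it contains $\Ad(v)\ad X_1\cdots\ad X_r$. Thus it contains $\Ad(v)\Aa=\Aa$.
\end{proof}

\begin{dfn}
A tuple $x=(x_1,\dots,x_n)\in G^n$ is called {\bf full} if it consists of $q\geq 3$ consecutive
copies of a tuple $(b_1,\dots,b_d)$ such that $\Ad(b_1),\dots,\Ad(b_d)$ is a basis of $\Aa$.
\end{dfn}

For $x\in G^n$, $u\in\fg^n$ and $I=\{i_1<\dots<i_r\}\se\{1,\dots,n\}$, put
\[
x_I:=x_{i_1}\cdots x_{i_r},\qquad
u_I:=u_{i_1}+x_{i_1}u_{i_2}+\dots+x_{i_1}\cdots x_{i_{r-1}}u_{i_r}.
\]
The next lemma is an infinitesimal form of the fact that a semisimple representation is determined
by its character.

\begin{lem}\label{trace}
Let $x$ be full and let $u\in\fg^n$. Suppose that $u_I\in(1-x_I)\fg$ whenever $|I|$ is $2$ or $3$.
Then there is $Y\in\fg$ such that $u_i=(1-x_i)Y$ for all $i$.
\end{lem}
\begin{proof}
In this proof we write $x_i$ also for $\Ad(x_i)\in\Aa$, and we put $\dot x_i:=\ad(u_i)x_i\in\Aa$.
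For $I=\{i_1<\dots<i_r\}$ we have
\begin{equation}\label{leibniz}
\sum_{t=1}^r x_{i_1}\cdots\dot x_{i_t}\cdots x_{i_r}=\ad(u_I)x_I.
\end{equation}
If $u_I=(1-x_I)Z$, then the right side equals $\ad(Z)x_I-x_I\ad(Z)$. So \eqref{leibniz} has trace
zero for $r=2,3$.

For $1\leq\mu\leq q$, the entries $x_i$ of the $\mu$-th copy of $(b_1,\dots,b_d)$ form a basis of
$\Aa$. Let $D_\mu:\Aa\arr\Aa$ be the linear map which sends each of these $x_i$ to $\dot x_i$. The
case $r=2$ gives
\[
\tr\big(D_\mu(a)b+aD_\nu(b)\big)=0\qquad(a,b\in\Aa,\ \mu<\nu).
\]
Thus $D_\mu=-D_\nu^*$ for all $\mu\neq\nu$, where $*$ is the adjoint for the trace form. Since
$q\geq3$, all the $D_\mu$ are equal to one map $D$, and $D^*=-D$. The case $r=3$ now gives
\[
0=\tr\big(D(a)bc+aD(b)c+abD(c)\big)=\tr\big((D(a)b+aD(b)-D(ab))c\big)
\]
for all $a,b,c\in\Aa$. By Lemma~\ref{algebra}, $D$ is a derivation. Every derivation of a
finite-dimensional semisimple algebra in characteristic zero is inner. So $D(a)=wa-aw$ for some
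$w\in\Aa$, and
\[
\ad(u_i)=D(x_i)x_i^{-1}=w-x_iwx_i^{-1}.
\]
The trace form restricts to the Killing form on $\ad\fg$. Hence there is an orthogonal projection
$\Aa\arr\ad\fg$, and it commutes with conjugation by $x_i$. If it sends $w$ to $\ad Y$, then
$u_i=Y-x_iY$ for all $i$.
\end{proof}

Fix $x\in G^n$. A point $g=(g_1,\dots,g_n)\in G^n$ determines the configuration
$y=(y_1,\dots,y_n)$, where $y_i:=g_ix_ig_i^{-1}$. Define
\[
\phi:G^n\arr G,\qquad \phi(g):=y_1\cdots y_n.
\]
If $\pi:E\arr G$ is a central extension and lifts $\tilde x_i\in E$ of the $x_i$ are chosen, we put
$\tilde y_i:={}^{g_i}\tilde x_i$ and define
\[
\Phi:G^n\arr E,\qquad \Phi(g):=\tilde y_1\cdots\tilde y_n.
\]
Then $\pi\circ\Phi=\phi$.

\begin{dfn}
Let $g\in G^n$, let $I\se\{1,\dots,n\}$ be non-empty and let $z\in G$ commute with $y_I$. For
$j\notin I$ put $p_j:=\prod_{i\in I,\,i<j}y_i$. The {\bf twist} of $g$ along $I$ by $z$ is the
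point $g'\in G^n$ given by
\[
g_i':=zg_i\quad(i\in I),\qquad g_j':=zp_j^{-1}z^{-1}p_jg_j\quad(j\notin I).
\]
\end{dfn}

\begin{lem}\label{twist}
With this notation, $\Phi(g')=\Phi(g)\,[\tilde z,\tilde y_I]$ for any lift $\tilde z$ of $z$. In
particular, $\phi(g')=\phi(g)$.
\end{lem}
\begin{proof}
Moving the factors with index in $I$ to the right, we get
\[
\Phi(g)=\Big(\prod_{j\notin I}{}^{p_j}\tilde y_j\Big)\,\tilde y_I.
\]
The twist replaces $p_j$ by $p_j'=zp_jz^{-1}$, and $p_j'g_j'=p_jg_j$. So it does not change
${}^{p_j}\tilde y_j={}^{p_jg_j}\tilde x_j$. It replaces $\tilde y_I$ by
${}^z\tilde y_I=[\tilde z,\tilde y_I]\,\tilde y_I$. The commutator lies in $\ker\pi$, and so it is
central.
\end{proof}

Let $\mathbf 1=(1,\dots,1)\in G^n$ and $Z\in\fg^{x_I}$. Twisting $\mathbf 1$ along $I$ by
$\exp(sZ)$ gives a curve in $G^n$. Its tangent vector $\xi=\xi(I,Z)\in\fg^n$ at $s=0$ is given by
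\[
\xi_i=Z\quad(i\in I),\qquad \xi_j=Z-p_j^{-1}Z\quad(j\notin I),
\]
where now $p_j=\prod_{i\in I,\,i<j}x_i$.

\begin{prp}\label{span}
Let $x$ be full. Then the differential $d\phi:\fg^n\arr\fg$ of $\phi$ at $\mathbf 1$ is surjective.
Its kernel is spanned by the vectors $\xi(I,Z)$ with $1\leq|I|\leq3$ and $Z\in\fg^{x_I}$.
\end{prp}
\begin{proof}
We have $d\phi(\xi)=\sum_i x_1\cdots x_{i-1}(1-x_i)\xi_i$. Let $Y$ be orthogonal to the image. By
\eqref{perp} and induction on $i$, the vector $Y$ is fixed by every $x_i$. Then $kY$ is stable
under $\Aa$, so it is an ideal of $\fg$. Hence $Y=0$, and $d\phi$ is surjective.

Let $P$ be the span of the vectors $\xi(I,Z)$ in the statement. By Lemma~\ref{twist},
$P\se\ker d\phi$. It is therefore enough to show that $\dim P^\perp\leq\dim\fg$, where $\fg^n$
carries the form $\sum_i\kappa(\eta_i,\xi_i)$. For $\eta\in\fg^n$ put
\[
S_0:=0,\qquad S_i:=\eta_1+\dots+\eta_i,\qquad u_i:=S_{i-1}-x_iS_i.
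\]
The linear map $\eta\mapsto u$ is injective, because $u=0$ gives $S_i=x_i^{-1}S_{i-1}$ for all $i$.
Let $I=\{i_1<\dots<i_r\}$ and put $i_0=0$ and $i_{r+1}=n+1$. Then
\[
\sum_{j\notin I}p_j\eta_j=\sum_{t=0}^{r}x_{i_1}\cdots x_{i_t}\,(S_{i_{t+1}-1}-S_{i_t})
=u_I+x_IS_n.
\]
Hence for $Z\in\fg^{x_I}$,
\[
\sum_i\kappa\big(\eta_i,\xi(I,Z)_i\big)=\kappa\Big(S_n-\sum_{j\notin I}p_j\eta_j,\,Z\Big)
=\kappa\big((1-x_I)S_n-u_I,Z\big)=-\kappa(u_I,Z).
\]
If $\eta\in P^\perp$, then \eqref{perp} gives $u_I\in(1-x_I)\fg$ for $1\leq|I|\leq3$. By
Lemma~\ref{trace}, $u$ lies in the image of the map $\fg\arr\fg^n$, $Y\mapsto((1-x_i)Y)_i$. This
proves the required inequality.
\end{proof}

\section{Central extensions and Cartan subalgebras}\label{sec2}

\begin{dfn}
Let $G$ be a Lie group and let $\pi:E\arr G$ be a surjective homomorphism of abstract groups. A
{\bf local splitting} of $\pi$ is a map $\lambda$ from a neighborhood of $1\in G$ to $E$ such that
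$\pi(\lambda(v))=v$ and $\lambda(vw)=\lambda(v)\lambda(w)$ for all $v,w$ close enough to $1$.
\end{dfn}

\begin{rem}\label{monodromy}
Let $G$ be real, connected and simply connected. By the monodromy principle
\cite[Chap.~II, \S VII]{chevalley}, a local splitting agrees near $1$ with a homomorphism
$G\arr E$. Every neighborhood of $1$ generates $G$, so this homomorphism is a section of $\pi$.
\end{rem}

The following criterion is the source of all our results. No topology on $E$ and no condition on
$\ker\pi$ is assumed.

\begin{thm}\label{criterion}
Let $G$ be a Lie group with semisimple Lie algebra $\fg$, let $\ft$ be a Cartan subalgebra of $\fg$
and let $\pi:E\arr G$ be a central extension of abstract groups. Suppose that, for some
neighborhood $\Omega$ of $0$ in $\ft$, any two elements of $\pi^{-1}(\exp\Omega)$ commute. Then
$\pi$ has a local splitting.
\end{thm}
\begin{proof}
We may assume that $\fg\neq0$, that $G=G_0$, and that $\Omega$ is open and contained in $L$.

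{\it Step 1: the choice of a configuration.}
We have $\fg=\ft\oplus\ft^\perp$. Let $\Omega'$ be the open set of all $X\in\Omega$ such that
$1-e^{\ad X}$ is invertible on $\ft^\perp$. For such $X$ we have $\fg^{\exp X}=\ft$. Consider the
map
\begin{equation}\label{conj}
G\times\Omega'\arr G,\qquad (a,X)\mapsto a\exp(X)a^{-1}.
\end{equation}
Its differential at $(1,X)$ has image $(1-e^{\ad X})\fg+\ft=\fg$. By equivariance it is a
submersion everywhere. So its image $\UU$ is open.

If $H\in\ft$ is regular and small enough, then $H,2H,3H\in\Omega'$. Hence $\exp H$ has an open
neighborhood $V$ such that every product of one, two or three elements of $V$ lies in $\UU$. By
Lemma~\ref{algebra} there are $b_1,\dots,b_d\in V$ whose images form a basis of $\Aa$. Fix lifts
$\tilde b_1,\dots,\tilde b_d\in E$. For $q\geq3$, let $x$ be the full tuple made of $q$ copies of
$(b_1,\dots,b_d)$, with these lifts, and let $n=qd$. Denote the maps of Section~\ref{sec1} by
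$\phi_q$ and $\Phi_q$, and put $c_q:=\phi_q(\mathbf 1)$. By Proposition~\ref{span}, $\phi_q$ has an
analytic section $\rho_q$ near $c_q$ with $\rho_q(c_q)=\mathbf 1$. Then
$\sigma_q:=\Phi_q\circ\rho_q$ is a set-theoretic section of $\pi$ near $c_q$.

{\it Step 2: we have $\Phi_q=\sigma_q\circ\phi_q$ on a neighborhood of $\mathbf 1$.}
Let $1\leq|I|\leq3$. Then $x_I\in\UU$. A local section of \eqref{conj} gives an analytic map $a_I$
from a neighborhood of $x_I$ to $G$ such that
\[
a_I(\gamma)^{-1}\gamma\,a_I(\gamma)\in\exp\Omega'.
\]
In particular, $a_I(x_I)\ft=\fg^{x_I}$. For $g\in G^n$ near $\mathbf 1$ and $Z\in\Omega$, put
\[
z:=a_I(y_I)\exp(Z)\,a_I(y_I)^{-1}.
\]
The elements $z$ and $y_I$ lie in the same conjugate of $\exp\Omega$. So their lifts to $E$
commute. Let $\tau_I(g,Z)$ be the twist of $g$ along $I$ by $z$. The map $\tau_I$ is analytic,
$\tau_I(g,0)=g$, and by Lemma~\ref{twist},
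\begin{equation}\label{inv}
\Phi_q(\tau_I(g,Z))=\Phi_q(g).
\end{equation}

Let $I_1,\dots,I_N$ be all the subsets with one, two or three elements. For $h\in G$ near $c_q$
and $Z_1,\dots,Z_N\in\ft$ near $0$, put
\[
\Theta(h,Z_1,\dots,Z_N):=\tau_{I_N}\big(\cdots\tau_{I_2}(\tau_{I_1}(\rho_q(h),Z_1),Z_2)\cdots,
Z_N\big).
\]
The image of the differential of $\Theta$ at $(c_q,0,\dots,0)$ is spanned by the image of $d\rho_q$
and the vectors $\xi(I_j,Z)$ with $Z\in\fg^{x_{I_j}}$. By Proposition~\ref{span} it is $\fg^n$.
Hence the image of $\Theta$ is a neighborhood of $\mathbf 1$. If $g=\Theta(h,Z_1,\dots,Z_N)$, then
\eqref{inv} gives $\Phi_q(g)=\sigma_q(h)$. Applying $\pi$ we get $\phi_q(g)=h$. This proves Step 2.

{\it Step 3: the splitting.}
Put $c:=c_3$ and $\sigma:=\sigma_3$. For $h,h'$ near $c$, Step 2 with $q=6$ gives
\[
\sigma(h)\sigma(h')=\Phi_6\big(\rho_3(h),\rho_3(h')\big)=\sigma_6(hh').
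\]
So for $v,w$ near $1$ we have $\sigma(cvw)\sigma(w^{-1}c)=\sigma(cv)\sigma(c)$, that is,
\[
\sigma(cv)^{-1}\sigma(cvw)=\sigma(c)\sigma(w^{-1}c)^{-1}.
\]
The right side does not depend on $v$. Hence the left side is equal to its value at $v=1$, which we
call $\lambda(w):=\sigma(c)^{-1}\sigma(cw)$. Then $\pi(\lambda(w))=w$ and
\[
\lambda(v)\lambda(w)=\sigma(c)^{-1}\sigma(cv)\cdot\sigma(cv)^{-1}\sigma(cvw)=\lambda(vw).\qedhere
\]
\end{proof}

\begin{cor}\label{torus}
Let $G$ be a connected semisimple real Lie group with universal cover $\widetilde G$, and let $\ft$
be any Cartan subalgebra of $\fg$. Then the sequence
\begin{equation}\label{ganea}
0\arr H_2(\widetilde G,\z)\arr H_2(G,\z)\arr\pi_1(G)\arr0
\end{equation}
is exact, and $H_2(\widetilde G,\z)$ is generated by the classes $\cc(\exp X,\exp Y)$ with
$X,Y\in\ft$. In particular, the sequence of Theorem {\rm B} is exact.
\end{cor}
\begin{proof}
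A connected semisimple real Lie group is perfect as an abstract group. So \eqref{ganea} follows
from Ganea's exact sequence \cite{ganea}
\[
\pi_1(G)\otimes H_1(\widetilde G,\z)\arr H_2(\widetilde G,\z)\arr H_2(G,\z)\arr\pi_1(G)\arr
H_1(\widetilde G,\z).
\]
Let $A$ be the quotient of $H_2(\widetilde G,\z)$ by the subgroup generated by the given classes.
Since $H^2(\widetilde G,A)={\rm Hom}(H_2(\widetilde G,\z),A)$, the quotient map defines a central
extension of $\widetilde G$ with kernel $A$. If $a,b\in\widetilde G$ commute, then the commutator
of their lifts is the image of $\cc(a,b)$ in $A$. Thus Theorem~\ref{criterion} applies with
$\Omega=\ft$. By Remark~\ref{monodromy} the extension splits. Hence the quotient map is zero, that
is, $A=0$.
\end{proof}

\section{Finite extensions of Lie groups}\label{sec3}

In this section $\fg$ is arbitrary.

\begin{prp}\label{central}
Let $G$ be a Lie group and let $\pi:E\arr G$ be a central extension of abstract groups whose kernel
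is annihilated by an integer $m\geq1$. Then $\pi$ has a local splitting, and any two local
splittings agree near $1$.
\end{prp}
\begin{proof}
For $X\in\fg$ near $0$ define
\[
s(\exp X):=e^m,\qquad\text{where $e\in E$ is a lift of $\exp(X/m)$.}
\]
This does not depend on the choice of $e$. Therefore
\begin{equation}\label{equiv}
{}^gs(v)=s(gvg^{-1})
\end{equation}
for all $g$ and $v$ near $1$. If $\lambda$ is a local splitting, then
$\lambda(\exp X)=\lambda(\exp(X/m))^m=s(\exp X)$ for small $X$. This proves uniqueness. It also
shows that $s$ is a local splitting as soon as there is one.

Let $X,Y\in\fg$ be small with $[X,Y]=0$. Let $e$ and $f$ be lifts of $\exp(X/m)$ and $\exp Y$. Then
$[e,f]\in\ker\pi$, so $[e^m,f]=[e,f]^m=1$. Thus
\begin{equation}\label{commute}
\text{any lifts of $\exp X$ and $\exp Y$ commute.}
\end{equation}

We prove existence by induction on $\dim\fg$. If $\fg$ is semisimple, we use \eqref{commute} and
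Theorem~\ref{criterion}. If $\fg$ is abelian, then \eqref{commute}, applied to $X/m$ and $Y/m$,
gives $s(\exp(X+Y))=s(\exp X)s(\exp Y)$ for small $X$ and $Y$.

In all other cases $\fg=\fn\oplus\fh$ as a vector space, where $\fn$ is a proper ideal and $\fh$ is
a proper subalgebra. Indeed, if $\fg$ is solvable, take an ideal of codimension one and a line.
Otherwise take the radical and a Levi subalgebra. The inclusions of $\fn$ and $\fh$ are the
differentials of homomorphisms of Lie groups $N\arr G$ and $H\arr G$
\cite[Chap.~III, \S\S6, 7]{bourbaki}. We apply the induction hypothesis to the pull-backs of $\pi$
to $N$ and to $H$. It shows that $s$ is multiplicative on the exponentials of small elements of
$\fn$, and also on those of $\fh$.

Every element of $G$ near $1$ is uniquely a product $vh$, where $v$ and $h$ are exponentials of
small elements of $\fn$ and $\fh$. Put $\lambda(vh):=s(v)s(h)$. By \eqref{equiv}, for $vh$ and
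$v'h'$ near $1$,
\[
\lambda(vh)\lambda(v'h')=s(v)\,s(hv'h^{-1})\,s(h)s(h')=s(vhv'h^{-1})\,s(hh')=\lambda(vhv'h').
\qedhere
\]
\end{proof}

\begin{thm}\label{cover}
Let $G$ be a real or $p$-adic Lie group and let $\pi:E\arr G$ be a surjective homomorphism of
abstract groups with finite kernel. Then $E$ has a unique group topology for which $\pi$ is a local
homeomorphism.
\end{thm}
\begin{proof}
The centralizer $C$ of $\ker\pi$ is a normal subgroup of $E$ of finite index $r$. It contains all
$r$-th powers. Every element of $G$ near $1$ is the $r$-th power of an element near $1$. Hence
$\pi(C)$ is open in $G$, and every local splitting of $\pi$ takes its values in $C$ near $1$. The
extension $C\arr\pi(C)$ is central with finite kernel. By Proposition~\ref{central}, $\pi$ has a
local splitting $\lambda$, and the germ of $\lambda$ at $1$ is unique.

For $e\in E$, the map $v\mapsto e\lambda(\pi(e)^{-1}v\pi(e))e^{-1}$ is also a local splitting. So
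it agrees with $\lambda$ near $1$. It follows that the sets $\lambda(U)$, where $U$ runs over the
small neighborhoods of $1$ in $G$, form a basis of neighborhoods of $1$ for a group topology on
$E$. For this topology $\pi$ is a local homeomorphism.

Conversely, for any group topology with this property, the local inverse of $\pi$ at $1$ is a local
splitting. Its germ determines the topology, which is therefore unique.
\end{proof}

For a real Lie group $G$, let $F(\fg)$ be the homotopy fibre of $BG^\delta\arr BG$. Up to homotopy
it does not change when $G$ is replaced by the universal cover of its identity component
\cite{milnor}. So it depends only on $\fg$, and it does so functorially. Fix a prime $\ell$ and put
\[
h_i(\fg):=\widetilde H_i(F(\fg),\F_\ell).
\]

\begin{cor}\label{milnor2}
For every real Lie group $G$ and every $i\leq2$ we have $h_i(\fg)=0$, and the map
$H_i(G,\F_\ell)\arr H_i(BG,\F_\ell)$ is an isomorphism.
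\end{cor}
\begin{proof}
Let $\widetilde G$ be the connected and simply connected group with Lie algebra $\fg$. It is
generated by one-parameter subgroups, which are divisible. So $H^1(\widetilde G,\F_\ell)=0$. By
Proposition~\ref{central} and Remark~\ref{monodromy}, $H^2(\widetilde G,\F_\ell)=0$. The homotopy
fibre of $F(\fg)\arr B\widetilde G^\delta$ is the space $\widetilde G$, which is $2$-connected.
Hence $h_i(\fg)\simeq\widetilde H_i(\widetilde G,\F_\ell)=0$ for $i\leq2$. The second claim follows
from the Serre spectral sequence of $F(\fg)\arr BG^\delta\arr BG$.
\end{proof}

\begin{cor}\label{padic}
Let $G$ be a compact $p$-adic Lie group and let $A$ be a finite discrete $G$-module. Then the map
$H^2_{\rm cont}(G,A)\arr H^2(G,A)$ is an isomorphism.
\end{cor}
\begin{proof}
The two groups classify the profinite extensions and the abstract extensions of $G$ with kernel
$A$. The topology given by Theorem~\ref{cover} on an abstract extension is compact, Hausdorff and
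totally disconnected. This proves surjectivity. Suppose that a profinite extension is equivalent to
$A\rtimes G$ as an abstract extension. By the uniqueness in Theorem~\ref{cover}, its topology is
the product topology. This proves injectivity.
\end{proof}

\begin{exa}
Let $D$ be a central division algebra over a finite extension of $\q_p$. The group $\SL_1(D)$ is a
compact $p$-adic Lie group with no non-trivial unipotent elements, so it has no root subgroups.
Prasad and Raghunathan \cite{pr} studied its topological central extensions. By
Theorem~\ref{cover}, these include all its abstract central extensions with finite kernel.
\end{exa}

\begin{rem}
Corollary~\ref{padic} does not extend to all finitely presented pro-$p$ groups. If $G$ is the free
pro-$p$ group on two generators, then $H^2_{\rm cont}(G,\F_p)=0$, while Ivanov and Mikhailov
\cite{im} proved that $H_2(G,\F_p)$ is uncountable.
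\end{rem}

\section{The Schur multiplier of a semisimple Lie group}\label{sec4}

From now on $k=\R$. We identify $H_2(\SL(\C),\z)$ with $K_2(\C)$. A homomorphism
$\rho:G\arr\SL_N(\C)$ then induces a map $\rho_*:H_2(G,\z)\arr K_2(\C)$. We need the following
known facts.

\begin{prp}\label{known}
{\rm (i)} The group $K_2(\C)$ is uniquely divisible.
\par {\rm (ii)} For diagonal matrices $a,b\in\SL_N(\C)$ with entries $a_j$ and $b_j$, the class
$\cc(a,b)$ maps to $\sum_j\{a_j,b_j\}\in K_2(\C)$.
\par {\rm (iii)} If $G$ is a simply connected complex simple Lie group, then
$H_2(G,\z)\simeq K_2(\C)$.
\par {\rm (iv)} Let $S$ be $\SU(2)$ or the universal cover of $\SL_2(\R)$. The standard map
$\iota:S\arr\SL_2(\C)$ induces an isomorphism of $H_2(S,\z)$ onto $K_2(\C)^+$.
\end{prp}
\begin{proof}
See \cite{bass-tate} for (i), \cite[\S8]{milnorK} for (ii) and \cite{matsumoto} for (iii). For (iv)
see \cite{sah-wagoner}, \cite{sah1} and \cite[Chap.~9]{dupont}.
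\end{proof}

Let $G$ be a connected and simply connected Lie group. For an abelian subalgebra $\fa$ of $\fg$,
the formula
\[
\beta(X,Y):=\cc(\exp X,\exp Y)
\]
defines a homomorphism $\beta:\bigwedge^2_\z\fa\arr H_2(G,\z)$. We denote its image by $M(\fa)$.
For a semisimple subalgebra $\fh$, let $M(\fh)$ be the image of $H_2(H,\z)\arr H_2(G,\z)$, where
$H$ is the simply connected group with Lie algebra $\fh$. By Corollary~\ref{torus},
\begin{equation}\label{cartan}
M(\fh)=M(\ft)\qquad\text{for every Cartan subalgebra $\ft$ of $\fh$.}
\end{equation}
Moreover,
\begin{equation}\label{orth}
\beta(X,Y)=0\qquad\text{if $Y\in\fh$ and $[X,\fh]=0$,}
\end{equation}
because $\cc(\exp X,-)$ defines a homomorphism from the perfect group $H$ to an abelian group.

\begin{lem}\label{weyl}
Let $\fa$ be an abelian subalgebra of $\fg$ and let $R\se\fa$ be an irreducible root system which
spans $\fa$. If $\beta$ is invariant under the Weyl group $W$ of $R$, then $M(\fa)=M(\R v)$ for any
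$v\in R$.
\end{lem}
\begin{proof}
Let $V$ be the $\q$-span of $R$. Then $\fa=V\otimes_\q\R$ and
\[
\textstyle\bigwedge^2_\z\fa=\bigwedge^2_\q\fa\simeq
\big({\rm Sym}^2_\q V\otimes\bigwedge^2_\q\R\big)\oplus
\big(\bigwedge^2_\q V\otimes{\rm Sym}^2_\q\R\big).
\]
Every $W$-invariant bilinear form on $V$ is a multiple of one positive definite symmetric form.
Hence $(\bigwedge^2_\q V)_W=0$, and $({\rm Sym}^2_\q V)_W$ is spanned by the class of $v^2$. So the
map $\bigwedge^2_\z(\R v)\arr(\bigwedge^2_\z\fa)_W$ is surjective.
\end{proof}

\begin{prp}\label{rankone}
If $\fg$ is absolutely simple, then it has a simple subalgebra $\fs$ of dimension three such that
$H_2(G,\z)=M(\fs)$.
\end{prp}
\begin{proof}
By the classification of real forms \cite[Chap.~VI and App.~C]{knapp}, one of the following three
cases occurs.

{\it Case 1: $\fg$ is split or has a compact Cartan subalgebra.}
Choose a Cartan subalgebra $\ft$ on which the roots are all real or all imaginary. Accordingly, put
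$v_\alpha=\alpha^\vee$ or $v_\alpha=\sqrt{-1}\,\alpha^\vee$ for each root $\alpha$. The vectors
$v_\alpha$ form an irreducible root system in $\ft$.

Since $\bar\alpha=\pm\alpha$, the copy of $\mathfrak{sl}_2(\C)$ in $\fg\otimes\C$ attached to
$\alpha$ is stable under conjugation. It meets $\fg$ in a simple subalgebra $\fs_\alpha$ of
dimension three, which contains $v_\alpha$ and commutes with $\ker\alpha\se\ft$. By \eqref{orth},
\[
\beta(X+sv_\alpha,Y+tv_\alpha)=\beta(X,Y)+\beta(sv_\alpha,tv_\alpha)
\qquad(X,Y\in\ker\alpha,\ s,t\in\R).
\]
The right side does not change when $(s,t)$ is replaced by $(-s,-t)$. So $\beta$ is invariant under
every reflection of the root system. By \eqref{cartan} and Lemma~\ref{weyl},
\[
H_2(G,\z)=M(\ft)=M(\R v_\alpha)=M(\fs_\alpha).
\]

{\it Case 2: $\fg$ is $\mathfrak{sl}_n(\mathbb H)$ with $n\geq2$, or $\mathfrak e_{6(-26)}$.}
Let $\fg=\fk\oplus\mathfrak p$ be a Cartan decomposition with involution $\theta$. Let $\fa$ be a
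maximal abelian subspace of $\mathfrak p$ and let $\fm$ be its centralizer in $\fk$. The pair
$(\fk,\fm)$ is $(\mathfrak{sp}(n),\su(2)^n)$ or $(\mathfrak f_4,\so(8))$. In both cases $\fk$ is
simple and $\fm$ is semisimple. If $\ft_0$ is a Cartan subalgebra of $\fm$, then $\ft_0\oplus\fa$
is a Cartan subalgebra of $\fg$. By \eqref{cartan} and \eqref{orth},
\[
H_2(G,\z)=M(\ft_0)+M(\fa)\se M(\fk)+M(\fa).
\]

The restricted root system is irreducible, and its Weyl group acts on $\fa$ by inner automorphisms
of $G$. So Lemma~\ref{weyl} gives $M(\fa)=M(\R\alpha^\vee)$ for a restricted root $\alpha$. Let $X$
be a non-zero root vector for $\alpha$. Then $X$, $\theta X$ and $\alpha^\vee$ span a copy of
$\mathfrak{sl}_2(\R)$, in which $\R\alpha^\vee$ and $\R(X+\theta X)$ are Cartan subalgebras. By
\eqref{cartan},
\[
M(\fa)=M(\R(X+\theta X))\se M(\fk).
\]
Hence $H_2(G,\z)=M(\fk)$, and we conclude by applying Case 1 to $\fk$.

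{\it Case 3: $\fg=\so(p,q)$ with $p$ and $q$ odd and $p+q\geq6$.}
Write the quadratic space as an orthogonal sum of non-degenerate planes $P_0,\dots,P_m$. Then
$\bigoplus_i\so(P_i)$ is a Cartan subalgebra. For $j\neq i$, the line $\so(P_j)$ lies in the
semisimple algebra $\so(P_i^\perp)$, which commutes with $\so(P_i)$. By \eqref{cartan} and
\eqref{orth}, $H_2(G,\z)=\sum_iM(\so(P_i))$.

If two non-degenerate planes $P$ and $Q$ lie in one non-degenerate subspace of dimension three,
then $M(\so(P))=M(\so(Q))$ by \eqref{cartan}. Choose anisotropic vectors $e_i\in P_i$. For
$i\geq1$ we get
\[
M(\so(P_i))=M(\so(\R e_0+\R e_i))=M(\so(P_0)).
\]
So we may take $\fs=\so(P_0+\R e_1)$.
\end{proof}

Sah \cite{sah1} proved the next theorem for all $\fg$ except the ten forms mentioned in the
introduction.

\begin{thm}\label{schur}
Let $G$ be a connected and simply connected real Lie group with absolutely simple Lie algebra, and
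let $\rho:G\arr\SL_N(\C)$ be a non-trivial continuous homomorphism. Then $\rho_*$ is an isomorphism
of $H_2(G,\z)$ onto $K_2(\C)^+$.
\end{thm}
\begin{proof}
By Proposition~\ref{rankone}, there is a non-trivial homomorphism $f:S\arr G$, with $S$ as in
Proposition~\ref{known}(iv), such that $f_*:H_2(S,\z)\arr H_2(G,\z)$ is surjective. We have
$\rho\circ f=\rho'\circ\iota$ for a non-trivial algebraic representation $\rho'$ of $\SL_2(\C)$.
Let $n_1,\dots,n_N$ be the weights of $\rho'$.

By Corollary~\ref{torus}, $H_2(S,\z)$ is generated by classes $\cc(a,b)$ for which $\iota(a)$ and
$\iota(b)$ are diagonal. By Proposition~\ref{known}(ii),
\[
2\,\rho_*\circ f_*=(n_1^2+\dots+n_N^2)\,\iota_*
\]
on these classes, and hence on $H_2(S,\z)$. By parts (i) and (iv) of the same proposition,
$\rho_*\circ f_*$ is an isomorphism onto $K_2(\C)^+$. Since $f_*$ is surjective, the same is true
of $\rho_*$.
\end{proof}

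\begin{cor}\label{schur-all}
Let $G$ be a connected real Lie group whose Lie algebra is the sum of $r$ absolutely simple ideals
and $s$ complex simple ideals. Then
\[
H_2(G,\z)\simeq\pi_1(G)\oplus(K_2(\C)^+)^r\oplus K_2(\C)^s.
\]
\end{cor}
\begin{proof}
The universal cover $\widetilde G$ is the product of its simple factors, and these are perfect. The
K\"unneth formula, Theorem~\ref{schur} and Proposition~\ref{known}(iii) give
$H_2(\widetilde G,\z)\simeq(K_2(\C)^+)^r\oplus K_2(\C)^s$. This group is divisible, so the sequence
\eqref{ganea} splits.
\end{proof}

\section{The third homology of the compact groups of type $E$}\label{sec5}

In this section homology has coefficients in $\F_\ell$ unless others are indicated. By
Corollary~\ref{milnor2} and the K\"unneth formula,
\[
h_3(\fg\oplus\fg')\simeq h_3(\fg)\oplus h_3(\fg').
\]
If $\fg$ is abelian, then $h_3(\fg)=0$, since $F(\fg)$ is the classifying space of a $\q$-vector
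space. If $G$ is connected, then Corollary~\ref{milnor2} and the relative Serre spectral sequence
give
\begin{equation}\label{rel}
H_i(BG,BG^\delta)=0\quad(i\leq3),\qquad H_4(BG,BG^\delta)\simeq h_3(\fg),
\end{equation}
naturally in $G$. For any $G$, the vanishing of $h_3(\fg)$ implies Milnor's conjecture in degree
three. We need three more known facts.

\begin{prp}\label{known3}
{\rm (i)} If $G$ has finitely many components, then $H_i(G)\arr H_i(BG)$ is surjective for all $i$.
\par {\rm (ii)} For the compact orthogonal groups, $H_i(\Oo(n+1),\Oo(n);\z)=0$ for $i\leq n$.
\par {\rm (iii)} The group $H_3(\SU(2),\z)$ is divisible.
\end{prp}
\begin{proof}
See \cite{milnor} for (i) and \cite{sah1} for (ii). For (iii) see \cite[Chap.~9]{dupont}, which
builds on \cite{dps}, \cite{sah3} and \cite{bbd}.
\end{proof}

These facts have the following direct consequence.

\begin{lem}\label{odd}
For odd $n\geq3$ we have $h_3(\so(n))=0$.
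\end{lem}
\begin{proof}
By Proposition~\ref{known}, $H_2(\SU(2),\z)$ is torsion free. Together with
Proposition~\ref{known3}(iii) this gives $H_3(\SU(2))=0$. By Proposition~\ref{known3}(i) and
\eqref{rel}, $h_3(\so(3))=0$. Hence $H_3(\Oo(3))\arr H_3(B\Oo(3))$ is an isomorphism.

The map $H_3(\Oo(3))\arr H_3(\Oo(n))$ is surjective by Proposition~\ref{known3}(ii). The map
$H_3(B\Oo(3))\arr H_3(B\Oo(n))$ is injective: for $\ell=2$ use Stiefel--Whitney classes, and for
odd $\ell$ its source is zero. It follows that $H_3(\Oo(n))\arr H_3(B\Oo(n))$ is injective. The
same then holds for the direct factor $\SO(n)$ of $\Oo(n)$. Now use Proposition~\ref{known3}(i) and
\eqref{rel} again.
\end{proof}

Let $K$ be a compact connected semisimple Lie group with Lie algebra $\fk$. Fix a maximal torus and
a set $\Pi$ of simple roots. For $J\se\Pi$, let $\fk_J$ be the semisimple subalgebra of $\fk$ with
simple roots $J$.

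\begin{prp}\label{levi}
If $|\Pi|\geq4$, then $h_3(\fk)$ is generated by the images of the groups $h_3(\fk_J)$, where $J$
runs over the connected subdiagrams of $\Pi$ with at most three vertices.
\end{prp}
\begin{proof}
Let $\Sigma$ be the unit sphere of $\fk$ and let the simplex $C$ be its intersection with the
closed Weyl chamber. Then $C$ is a strict fundamental domain for $K$. The stabilizer $K_\sigma$ of
an open face $\sigma$ of $C$ is the centralizer of a torus, so it is connected. Its Lie algebra is
the sum of an abelian ideal and some $\fk_J$ with $J\neq\Pi$.

The sphere $\Sigma$ is obtained by gluing the spaces $K/K_\sigma\times\sigma$. If we give the
quotients $K/K_\sigma$ the discrete topology, we obtain a simplicial complex $\Delta$ with a
continuous equivariant bijection $\Delta\arr\Sigma$. By the Iwasawa decomposition, $\Delta$ is the
Tits building of the complexification of $K$. Since $|\Pi|\geq4$, it is $2$-connected by the
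Solomon--Tits theorem \cite{ab}. The sphere $\Sigma$ is $3$-connected.

Let $X$ be the Borel construction for the action of $K$ on $\Sigma$, and let $X^\delta$ be the one
for the action of $K^\delta$ on $\Delta$. Filtering both by the skeleta of $C$, we obtain a
spectral sequence
\[
E^1_{p,q}=\bigoplus_{\dim\sigma=p}H_q(BK_\sigma,BK_\sigma^\delta)\Longrightarrow
H_{p+q}(X,X^\delta).
\]
By \eqref{rel}, $E^1_{p,q}=0$ for $q\leq3$. So $E^1_{0,4}\arr H_4(X,X^\delta)$ is surjective. The
following diagram commutes and has exact rows:
\[
\begin{tikzcd}
H_4(X)\ar[r]\ar[d]&H_4(X,X^\delta)\ar[r]\ar[d]&H_3(X^\delta)\ar[r]\ar[d]&H_3(X)\ar[d]\\
H_4(BK)\ar[r]&H_4(BK,BK^\delta)\ar[r]&H_3(BK^\delta)\ar[r]&H_3(BK).
\end{tikzcd}
\]
By the connectivity of $\Sigma$ and $\Delta$, the first and third vertical maps are surjective and
the fourth is injective. So the second is surjective. By \eqref{rel}, $h_3(\fk)$ is therefore
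generated by the images of the groups $h_3(\fk_J)$ with $J\neq\Pi$. The claim follows by induction
on $|\Pi|$ and the additivity of $h_3$.
\end{proof}

\begin{thm}\label{degree3}
If $\fk$ is the compact Lie algebra of type $E_6$, $E_7$ or $E_8$, then $h_3(\fk)=0$. Thus Milnor's
conjecture holds in degrees $i\leq3$ for every Lie group with Lie algebra $\fk$.
\end{thm}
\begin{proof}
Every connected subdiagram of $\Pi$ with at most three vertices lies in one of type $A_3$. By
Proposition~\ref{levi}, it is enough to show that $h_3(\fk_J)\arr h_3(\fk)$ is zero when $J$ is of
type $A_3$. This property is invariant under conjugation by the Weyl group.

The two subdiagrams of type $A_3$ of a diagram of type $A_4$ are conjugate. So we may slide $J$
along $\Pi$, one step at a time, until its middle vertex is the branch vertex. Then $J$ lies in the
subdiagram of type $D_4$. Up to triality, the corresponding inclusion of Lie algebras is the
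standard inclusion $\so(6)\se\so(8)$, which factors through $\so(7)$. The claim now follows from
Lemma~\ref{odd}.
\end{proof}

\begin{rem}\label{left}
We do not prove the conjecture in degree three for all Lie groups. For compact groups,
Lemma~\ref{odd} and Proposition~\ref{levi} reduce it to the four groups $\SU(3)$, $\SU(4)$,
${\rm Sp}(3)$ and $G_2$.
\end{rem}

\end{document}
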